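\documentclass[a4paper,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{setup}[subsection]{}
\theoremstyle{plain}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Prob}{Prob}

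\begin{document}
\title{Unitary representations of full groups and Kazhdan's property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The full group $[R]$ of an ergodic probability measure preserving equivalence relation $R$ is the bisection group of a measured groupoid. We classify its unitary representations in terms of representations of the groupoid of finite configurations of $R$. No locality hypothesis is imposed: the failure of locality is accounted for by tensor factors from an explicit countable list. We then determine when the Polish group $[R]$ has Kazhdan's property (T). For the orbit relation of a free action, this happens exactly if the associated $\mathrm{II}_1$ factor has property (T). Thus the full group of $\SL_3(\Z)\curvearrowright\T^3$ is a Kazhdan group, although property (T) of $R$ alone is not sufficient.
\end{abstract}

\tableofcontents

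\section*{Introduction and statement of results}
\addcontentsline{toc}{section}{Introduction and statement of results}

Let $R$ be an ergodic, measure preserving, countable Borel equivalence relation on a non-atomic standard probability space $(X,\mu)$. Its \emph{full group} $[R]$ consists of the automorphisms of $(X,\mu)$ whose graph lies in $R$. It is a Polish group for the metric $d(g,h)=\mu\{x\mid gx\neq hx\}$, and by Dye's theorem it determines $R$ (see \cite{Kec10}). We address two problems about these groups. What are their unitary representations? Which of them have property (T)?

Both problems have been solved for the group $\Aut(X,\mu)$ with its weak topology. Neretin \cite{Ner92} classified its representations, and Ibarluc\'ia \cite{Iba21} proved that it has property (T), as does every Roelcke precompact Polish group. The latter theorem does not apply to full groups, which are non-compact and have a bi-invariant metric (see \cite{Pes18} for property (T) in this class of groups). For hyperfinite $R$, the characters of $[R]$ were found by Dudko \cite{Dud11}. The closest earlier work is that of Carderi, Giraud and Le Ma\^itre \cite{CGL23}. They describe the non-free measure preserving boolean actions of $[R]$ through symmetric powers of $R$, and use these actions to characterise property (T) of the \emph{relation} $R$. To the best of our knowledge, the two problems above have remained open, and no group $[R]$ was known to have property (T).

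Our approach comes from Lie theory. Amiri and Schmeding \cite{AS19}, building on \cite{KSM02,Bos11}, showed that the representations of a Lie groupoid with enough bisections correspond to those jointly smooth representations of its bisection group which are \emph{semi-linear} and \emph{local}. An arrow is made to act through any bisection containing it, and locality ensures that the choice does not matter. Now $[R]$ is the group of measurable bisections of $R$. It also acts by bisections on the groupoid $\Conf(R)$, whose objects are the finite subsets of $X$ and whose arrows are the bijections with graph in $R$. The argument of \cite{AS19} then gives the following (see Section \ref{sect:prelim} for the definitions).\medskip

\textbf{Proposition A} \emph{Normal representations of the groupoid $\Conf(R)$ correspond to semi-linear and local unitary representations of $[R]$.}\medskip

In \cite{AS19}, semi-linearity and locality are hypotheses. We show that every unitary representation of $[R]$ is semi-linear in a canonical way, and we determine how far it can be from being local. The basic obstruction is the space $L^2_0(X)$ of functions of mean zero. For a Young diagram $\lambda$ with $m$ boxes, let $\rho_\lambda$ be the representation on the tensors of symmetry type $\lambda$ in $L^2_0(X)^{\otimes m}$. Call a representation of $\Conf(R)$ \emph{reduced} if, for every $Y\subseteq X$, the sections fixed by all elements of $[R]$ supported in $Y$ vanish on the configurations which meet $Y$.\medskip

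\textbf{Theorem B} \emph{Every continuous unitary representation $\pi$ of $[R]$ on a separable Hilbert space has the form
\[\pi\cong\bigoplus_\lambda \tau_\lambda\otimes\rho_\lambda ,\]
where each $\tau_\lambda$ is zero or is induced by a reduced normal representation of $\Conf(R)$. The intertwiners between two such sums are the bounded operators $\bigoplus_\lambda S_\lambda\otimes 1$, where the $S_\lambda$ are morphisms of groupoid representations. In particular, the $\tau_\lambda$ are unique up to isomorphism.}\medskip

By a theorem of Kittrell and Tsankov \cite{KT10}, every homomorphism from $[R]$ to a separable group is continuous. Hence Theorem B describes all representations of the abstract group $[R]$ on separable Hilbert spaces.

The quasi-invariant measures on configurations which occur in Theorem B may be singular with respect to the powers of $\mu$. This leads to an obstruction to property (T) which the representations of $R$ itself do not detect. We call $R$ \emph{pair-rigid} if almost invariant probability measures on pairs of distinct points cannot concentrate near the diagonal (Definition \ref{defn:rigid}). This is essentially the condition by which Ioana \cite{Ioa10} characterised the free actions that are rigid in the sense of Popa \cite{Pop06}.\medskip

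\textbf{Theorem C} \emph{The Polish group $[R]$ has property (T) if and only if $R$ has property (T) in the sense of Zimmer and is pair-rigid.}\medskip

For free actions, the two conditions combine to a familiar one. Let $L(R)$ denote the $\mathrm{II}_1$ factor of $R$.\medskip

\textbf{Theorem D} \emph{If $[R]$ has property (T), then $L(R)$ has property (T) in the sense of Connes and Jones. The converse holds if $R$ is the orbit relation of a free action of a countable group.}\medskip

Several tools used below have earlier sources. Projections onto the fixed vectors of small subgroups are the basis of the semigroup method of Olshanski and Neretin \cite{Ner96}. The passage from commuting projections to a random set follows the theory of spectral measures of noises \cite{Tsi04}. Finite configurations also govern the representations of $L^0(X,\T)$ \cite{Sol14}, and they appear in the study of diffeomorphism and homeomorphism groups \cite{VGG75,CM23}.

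Section \ref{sect:prelim} fixes notation and proves Proposition A. In Section \ref{sect:semi} we construct the canonical semi-linear structure, from which Theorem B is derived in Section \ref{sect:link}. Section \ref{sect:T} contains the proofs of Theorems C and D. Two lemmas on random sets are deferred to Appendix \ref{app}.

\section{Representations of full groups from groupoids}\label{sect:prelim}

We first describe the two kinds of representations from which all others will be assembled.

\begin{setup}[Conventions]\label{conv}
Subsets of $X$ are Borel and are usually taken modulo null sets. Partitions are finite and, outside the appendix, their cells have positive measure. We write $G=[R]$, and $G_Y\cong[R|Y]$ for the subgroup of elements supported in $Y$. Let $\Aut(Y)$ be the group of measure preserving automorphisms of $Y$ with the weak topology. If $\mu(Y)>0$, ergodicity has the following standard consequences \cite[Sections 3 and 4]{Kec10}.
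\begin{enumerate}[(i)]
\item Two subsets of $Y$ of equal measure are related by a bijection with graph in $R$, and every such bijection extends to an element of $G_Y$.
\item The group $G_Y$ is simple, and it is dense in $\Aut(Y)$.
\end{enumerate}
Representations are unitary and strongly continuous, and Hilbert spaces are separable. The only exceptions are the ultraproducts in Section \ref{sect:T}.
\end{setup}

\begin{setup}\label{setup:P}
For a representation $(\pi,H)$ of $G$, let $P_Y$ be the projection onto the $G_Y$-fixed vectors. Then $P_{Y'}\leq P_Y$ for $Y\subseteq Y'$, the projections of disjoint sets commute, and $\pi(g)P_Y\pi(g)^{-1}=P_{gY}$. The vector $P_Y\xi$ is the element of least norm in the closed convex hull of $\pi(G_Y)\xi$. Since $G_Y$ has diameter at most $\mu(Y)$, it follows that
\begin{equation}\label{eq:small}
P_Y\xi\rightarrow\xi\qquad\text{as }\mu(Y)\rightarrow0 .
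\end{equation}
\end{setup}

\subsection*{The configuration groupoid}
\addcontentsline{toc}{subsection}{The configuration groupoid}

Let $\Omega$ be the standard Borel space of finite subsets of $X$, including the empty set, and put $\Omega_Y=\{\omega\in\Omega\mid\omega\cap Y=\emptyset\}$. A measure or spectral measure on $\Omega$ is \emph{normal} if $\Omega_Z$ is conull for every $\mu$-null set $Z$. For a spectral measure $E$ we abbreviate $E_Y=E(\Omega_Y)$.

\begin{defn}
The groupoid $\Conf(R)$ has object space $\Omega$. Its arrows are the bijections $\gamma\colon\omega\rightarrow\omega'$ with $(\gamma(x),x)\in R$ for all $x\in\omega$. A \emph{normal representation} of $\Conf(R)$ consists of a normal quasi-invariant probability measure $\nu$ on $\Omega$, a measurable field of Hilbert spaces $H_\omega$, and a measurable family of unitaries $L(\gamma)\colon H_\omega\rightarrow H_{\omega'}$ which is multiplicative over an invariant conull set. It \emph{induces} the representation of $G$ on $\int^\oplus H_\omega\,d\nu(\omega)$ given by
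\begin{equation}\label{eq:ind}
(\tau(g)\xi)(\omega)=\Big(\frac{dg_*\nu}{d\nu}(\omega)\Big)^{1/2}L\big(g|_{g^{-1}\omega}\big)\,\xi(g^{-1}\omega).
\end{equation}
Morphisms are essentially bounded measurable fields of operators which intertwine the $L(\gamma)$. They are defined over the part of $\Omega$ on which the two measures are equivalent.
\end{defn}

\begin{defn}
Let $\tau$ be a homomorphism from $G$ to the unitary group of a Hilbert space $\cM$, and let $E$ be a normal spectral measure on $\Omega$ acting on $\cM$. The pair $(\tau,E)$ is
\begin{itemize}
\item \emph{semi-linear} if $\tau(g)E(B)\tau(g)^{-1}=E(gB)$ for all $g\in G$ and all Borel sets $B\subseteq\Omega$,
\item \emph{local} if it is semi-linear and $\tau(g)E_Y=E_Y$ for all $Y$ and all $g\in G_Y$.
\end{itemize}
Locality says that $E_Y\leq P_Y$. A local representation is \emph{reduced} if $E_Y=P_Y$ for all $Y$.
\end{defn}

A local $\tau$ is automatically continuous. Indeed, if $\nu$ is finite and normal, then $Y\mapsto\int_{|\omega|\leq k}|\omega\cap Y|\,d\nu$ is a finite measure which is absolutely continuous with respect to $\mu$. Hence $E_Y\xi\rightarrow\xi$ as $\mu(Y)\rightarrow0$, and locality gives
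\begin{equation}\label{eq:equi}
\|\tau(g)\xi-\tau(h)\xi\|\leq 2\,\|\xi-E_{\{g\neq h\}}\xi\| .
\end{equation}

The next result is Proposition A. Its proof is the measurable version of the argument in \cite{AS19}.

\begin{prop}\label{prop:A}
The representation \eqref{eq:ind} is local with respect to multiplication by indicator functions, and every local representation arises in this way. Morphisms of groupoid representations correspond to the intertwiners which commute with $E$.
\end{prop}

\begin{proof}
The first claim is read off from \eqref{eq:ind}. For the converse we need a countable group with enough bisections. By \cite{FM77}, $R$ is the union of the graphs of countably many Borel involutions $s$. Let $\Lambda$ be generated by the involutions which agree with one such $s$ on $U\cup sU$ and with the identity elsewhere, where $U$ runs through a countable algebra separating points. Two equivalent points can be exchanged by an element of $\Lambda$ which fixes any prescribed finite set of other points. Hence every arrow of $\Conf(R)$ is the restriction of an element of $\Lambda$.

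Let $(\tau,E)$ be local, and disintegrate $E$ as $\int^\oplus H_\omega\,d\nu(\omega)$ with non-zero fibres. By semi-linearity, $\nu$ is quasi-invariant, and each $\tau(h)$ with $h\in\Lambda$ is implemented as in \eqref{eq:ind} by a measurable field of unitaries $L(h,\omega)\colon H_\omega\rightarrow H_{h\omega}$. After discarding an invariant null set, these satisfy the cocycle identity. By locality we may also assume that $L(h,\omega)=1$ whenever $h|_\omega=\id$. Thus $L(h,\omega)$ depends only on the arrow $h|_\omega$, and we obtain a representation of $\Conf(R)$.

For arbitrary $g\in G$, split $\Omega$ into countably many Borel sets $B$, on each of which $g|_\omega=h|_\omega$ for a fixed $h\in\Lambda$. Locality gives $\tau(g)E(B)=\tau(h)E(B)$, so \eqref{eq:ind} holds for $g$. Finally, an operator commuting with $E$ is decomposable. It commutes with $\Lambda$, or equivalently with $G$, exactly if its fibres intertwine the $L(\gamma)$.
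\end{proof}

\begin{ex}\label{ex:one}
If $\nu$ lives on singletons, then it is equivalent to $\mu$ by ergodicity. In this case we recover the usual representations of $R$, with $G$ acting on their $L^2$-sections. The trivial representation of $R$ yields $L^2(X)=\C\oplus L^2_0(X)$, which is local but not reduced. A representation of $R$ without invariant sections is reduced, because an invariant section over $Y$ would extend to one over $X$.
\end{ex}

\subsection*{Tensor representations}
\addcontentsline{toc}{subsection}{Tensor representations}

Let $L^2_0(Y)\subseteq L^2(X)$ be the space of functions which are supported in $Y$ and have mean zero. For each Young diagram $\lambda$ with $m=|\lambda|\geq0$ boxes, fix a minimal projection of type $\lambda$ in the group algebra of the symmetric group $S_m$. Let $V^\lambda_Y$ be its range in $L^2_0(Y)^{\otimes m}$. Then $V^\lambda_Y\subseteq V^\lambda_{Y'}$ for $Y\subseteq Y'$. We denote the representation on $V^\lambda_X$ by $\rho_\lambda$.

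\begin{setup}[Neretin's theorem \cite{Ner92,Ner96}]\label{Neretin}
Let $\mu(Y)>0$. The representations of $\Aut(Y)$ on the spaces $V^\lambda_Y$ are irreducible and pairwise inequivalent. Every representation of $\Aut(Y)$ is a direct sum of copies of them.
\end{setup}

Every representation of $\Aut(Y)$ therefore has a \emph{degree operator} $D_Y$, which acts as $|\lambda|$ on the copies of $V^\lambda_Y$.

\begin{lem}\label{lem:tensor}
Let $Y\subseteq Y'$ and $B$ have positive measure.
\begin{enumerate}[(a)]
\item The complement $V^\lambda_{Y'}\ominus V^\lambda_Y$ is a sum of representations of $\Aut(Y)$ of degree less than $|\lambda|$.
\item On $L^2(X)^{\otimes m}$ we have $P_B=e_B^{\otimes m}$, where $e_B$ projects onto the functions constant on $B$.
\item Let $B_1,B_2,\ldots\subseteq X$ be independent sets of measure $\delta\in(0,1)$. In every representation of $\Aut(Y)$, the projections $P_{B_j\cap Y}$ converge weakly to $(1-\delta)^{D_Y}$.
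\end{enumerate}
\end{lem}

\begin{proof}
The group $\Aut(Y)$ acts trivially on $L^2(X)\ominus L^2_0(Y)$. Expanding the tensor power gives (a). The same expansion with $B$ in place of $Y$ gives (b), since positive tensor powers of $L^2_0(B)$ have no fixed vectors. For (c), note that $1_{B_j}\rightarrow\delta$ weakly. If $f\in L^2_0(Y)$, then the mean of $f$ over $B_j\cap Y$ tends to $0$, so $e_{B_j\cap Y}f\rightarrow(1-\delta)f$ weakly. Now apply (b) and \ref{Neretin}.
\end{proof}

\section{The semi-linear structure of a representation}\label{sect:semi}

In this section $(\pi,H)$ is an arbitrary representation of $G$. For a partition $\cC$ of a set $Y$, put $P_\cC=\prod_{C\in\cC}P_C$. These projections increase as $\cC$ is refined.

\begin{prop}\label{prop:E}
There is a unique normal spectral measure $E$ on $\Omega$ such that $E_Y=\sup_\cC P_\cC$ for all $Y$, where $\cC$ runs through the partitions of $Y$. The pair $(\pi,E)$ is semi-linear, and every intertwiner between representations of $G$ commutes with these spectral measures.
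\end{prop}

\begin{proof}
Define $E_Y$ by the formula, with $E_Y=1$ for null sets. If $Y$ and $Y'$ are disjoint, passing to strong limits gives $E_{Y\cup Y'}=E_YE_{Y'}=E_{Y'}E_Y$. Splitting $Y\cup Y'$ into three pieces shows that this holds for all $Y,Y'$. As $P_Y\leq E_Y$, \eqref{eq:small} allows us to apply Lemma \ref{lem:spectral}. The remaining claims follow from the corresponding properties of the $P_Y$, because the sets $\Omega_Y$ generate the Borel structure of $\Omega$.
\end{proof}

We call $E$ the \emph{canonical spectral measure} of $\pi$. Since $G_Y$ fixes every point of $\Omega_Y$, it preserves $E_YH$ and commutes there with all $E(B)$. Locality would mean that it acts trivially on this space. In general we have the following substitute.

\begin{lem}\label{lem:weak}
For $\mu(Y)>0$, the representation of $G_Y$ on $E_YH$ extends uniquely to a representation of $\Aut(Y)$.
\end{lem}

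\begin{proof}
Let $\xi=P_\cC\xi$ for a partition $\cC$ of $Y$, and let $g\in G_Y$. By \ref{conv}(i), some $h\in\prod_{C\in\cC}G_C$ agrees with $g$ on each set $C\cap g^{-1}C$. Then $\pi(g)\xi=\pi(gh^{-1})\xi$ and $d(gh^{-1},1)\leq\sum_C\mu(C\setminus g^{-1}C)$. Hence $\pi(g)\xi\rightarrow\xi$ as $g\rightarrow1$ weakly. Such vectors $\xi$ are dense in $E_YH$. So the representation is continuous for the weak topology on $G_Y$, and it extends by \ref{conv}(ii).
\end{proof}

\begin{lem}\label{lem:product}
Let $(\tau,E)$ be a reduced local representation on $\cM$, and let $(\rho,V)$ be a representation of $\Aut(X)$. For $\tau\otimes\rho$, the projection onto the $G_Y$-fixed vectors is $E_Y\otimes P_Y$, and the canonical spectral measure is $E\otimes1$.
\end{lem}

\begin{proof}
As the partition $\cC$ of $Y$ is refined, the group $\prod_C G_C$ shrinks to the identity in the weak topology. Hence $P_\cC\rightarrow1$ strongly on $V$. A $G_Y$-fixed vector in $\cM\otimes V$ is a $G_Y$-equivariant Hilbert--Schmidt operator $S\colon\overline V\rightarrow\cM$. As $\tau$ is reduced, $SP_\cC=P_\cC S=E_YS$, and in the limit $S=E_YS$. On $E_Y\cM\otimes V$ the group $G_Y$ acts in the second factor only, which gives the first claim. It follows that $P_\cC$ acts on $\cM\otimes V$ as $E_Y\otimes P_\cC$, and this tends to $E_Y\otimes1$.
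\end{proof}

By Lemma \ref{lem:weak}, the degree operator $D_Y$ is defined on $E_YH$. We say that $\pi$ has \emph{degree at most $m$} if $D_Y\leq m$ for all $Y$ of positive measure.

For a partition $\cC$ of $X$ and a union $Y$ of cells, let $\Omega_{\cC,Y}$ be the set of $\omega$ for which $Y$ is exactly the union of the cells not meeting $\omega$. These sets partition $\Omega$, and $\Omega_{\cC,Y}\subseteq\Omega_Y$. If $\cC'$ refines $\cC$, then each $\Omega_{\cC',Y'}$ lies in some $\Omega_{\cC,Y}$ with $Y\subseteq Y'$.

\begin{prop}\label{prop:degree}
Every non-zero representation of $G$ contains a non-zero subrepresentation of finite degree.
\end{prop}

\begin{proof}
For a partition $\cC$ of $X$ put $D_\cC=\bigoplus_YD_YE(\Omega_{\cC,Y})$, where $D_\emptyset=0$. Let $Z_{\cC,m}$ be the spectral projection of $D_\cC$ for $[0,m]$. By Lemma \ref{lem:tensor}(a), restriction from $\Aut(Y')$ to $\Aut(Y)$ does not raise degrees. So $Z_{\cC,m}$ decreases as $\cC$ is refined. The limit $Z_m$ commutes with $\pi(G)$, since $\pi(g)Z_{\cC,m}\pi(g)^{-1}=Z_{g\cC,m}$. Using the partitions $\{Y,X\setminus Y\}$ and Lemma \ref{lem:tensor}(a) again, we see that $Z_mH$ has degree at most $m$.

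It remains to show that $Z_m\rightarrow1$. Given $\xi\in H$ and $\varepsilon>0$, choose $\delta\in(0,1)$ with $\|\xi-P_B\xi\|\leq\varepsilon$ whenever $\mu(B)\leq\delta$. The vector $E(\Omega_{\cC,Y})P_B\xi$ is fixed by $G_{B\cap Y}$. Therefore
\[\sum_Y\|(1-P_{B\cap Y})E(\Omega_{\cC,Y})\xi\|^2\leq\sum_Y\|E(\Omega_{\cC,Y})(\xi-P_B\xi)\|^2\leq\varepsilon^2 .\]
Letting $B$ run through the sequence of Lemma \ref{lem:tensor}(c), we get $\langle(1-(1-\delta)^{D_\cC})\xi,\xi\rangle\leq\varepsilon^2$. If $(1-\delta)^m\leq1/2$, this gives $\|\xi-Z_{\cC,m}\xi\|^2\leq2\varepsilon^2$. As $m$ does not depend on $\cC$, the same bound holds for $Z_m$.
\end{proof}

\section{Recovering groupoid representations from the full group}\label{sect:link}

We now split off the tensor factor. The multiplicity spaces of a top degree representation $V^\lambda_Y$ will be glued, as $Y$ varies, to a local representation. In this section the sets $Y,Y'$ always have positive measure.

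\begin{setup}[Gluing]\label{glue}
Fix disjoint sets $Y_1,Y_2,\ldots$ of positive measure. Let $\Theta_i$ be the set of $\omega$ for which $i$ is the first index with $\omega\cap Y_i=\emptyset$. Since configurations are finite, the $\Theta_i$ partition $\Omega$.

Let $\cM,\cM'$ carry normal spectral measures. Suppose that $S_Y\colon E_Y\cM\rightarrow E_Y\cM'$ are uniformly bounded operators which commute with $E$, and that $S_Y$ extends $S_{Y'}$ whenever $Y\subseteq Y'$. Then $S=\bigoplus_iS_{Y_i}E(\Theta_i)$ is the unique bounded operator extending all $S_Y$. Indeed, on the range of $E_YE(\Theta_i)$ both $S_Y$ and $S_{Y_i}$ agree with $S_{Y\cup Y_i}$. The same argument applies to operators $E_Y\cM\rightarrow E_{gY}\cM$ which intertwine $E(B)$ and $E(gB)$.
\end{setup}

\begin{lem}\label{lem:dense}
Let $\cM$ carry a normal spectral measure. The subspaces
\[\cD_\cC=\bigoplus_{Y\neq\emptyset}E(\Omega_{\cC,Y})\cM\otimes V^\lambda_Y\]
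increase as the partition $\cC$ of $X$ is refined, and their union is dense in $\cM\otimes V^\lambda_X$.
\end{lem}

\begin{proof}
Monotonicity follows from $V^\lambda_Y\subseteq V^\lambda_{Y'}$. Let $v\in V^\lambda_X$, and let $T\in\cM$ be supported on $\{|\omega|\leq k\}$. If all cells have measure at most $\delta$, then $E(\Omega_{\cC,Y})T=0$ unless $\mu(Y)\geq1-k\delta$. The distance from $v$ to $V^\lambda_Y$ tends to $0$ as $\mu(Y)\rightarrow1$. Hence the distance from $T\otimes v$ to $\cD_\cC$ tends to $0$ with $\delta$.
\end{proof}

\begin{prop}\label{prop:split}
Every non-zero representation $(\pi,H)$ of finite degree contains a non-zero subrepresentation of the form $\tau\otimes\rho_\lambda$, where $\tau$ is local and reduced.
\end{prop}

\begin{proof}
Among the diagrams for which $V^\lambda_Y$ occurs in $E_YH$ for some $Y$, choose $\lambda$ with $|\lambda|$ maximal. Write $V_Y=V^\lambda_Y$ and
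\[\cM^Y=\Hom_{G_Y}(V_Y,E_YH).\]
By Schur's lemma, $T'^*T=\langle T,T'\rangle\id$ defines a Hilbert space structure on $\cM^Y$, and the evaluation $\cM^Y\otimes V_Y\rightarrow E_YH$ is isometric. The spectral measure $E$ acts on $\cM^Y$ by composition.

\paragraph{Step 1:} \emph{The spaces $\cM^Y$ glue.}
Let $Y\subseteq Y'$ and decompose $E_{Y'}H=\bigoplus_{|\kappa|\leq|\lambda|}\cK_\kappa\otimes V^\kappa_{Y'}$. By Lemma \ref{lem:tensor}(a), the $V_Y$-isotypic component of this space is $\cK_\lambda\otimes V_Y$. Hence restriction of operators is a unitary $\cM^{Y'}\rightarrow E_{Y'}\cM^Y$. These unitaries commute with $E$ and are transitive.

Put $\cM=\bigoplus_iE(\Theta_i)\cM^{Y_i}$. For every $Y$, the identifications
\[E(\Theta_i)\cM^Y\cong E(\Theta_i)\cM^{Y\cup Y_i}\cong E_YE(\Theta_i)\cM^{Y_i}\]
add up to a unitary $\cM^Y\rightarrow E_Y\cM$. It commutes with $E$ and, by transitivity, with restriction. So we may identify $\cM^Y$ with $E_Y\cM$, and the restriction maps become inclusions. In particular $\cM\neq0$.

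\paragraph{Step 2:} \emph{A local representation on $\cM$.}
For $g\in G$, the map $T\mapsto\pi(g)T\rho_\lambda(g)^{-1}$ is a unitary $\cM^Y\rightarrow\cM^{gY}$. These maps commute with restriction and intertwine $E(B)$ with $E(gB)$. By \ref{glue} they extend to an isometry $\tau(g)$ of $\cM$, and uniqueness of the extension shows that $\tau$ is a homomorphism. If $g\in G_Y$, then $\tau(g)$ fixes $\cM^Y$ pointwise, because the elements of $\cM^Y$ are $G_Y$-equivariant. Thus $(\tau,E)$ is local.

\paragraph{Step 3:} \emph{Evaluation embeds $\tau\otimes\rho_\lambda$ into $\pi$.}
Evaluation maps $E(\Omega_{\cC,Y})\cM\otimes V_Y$ isometrically into $E(\Omega_{\cC,Y})H$. This defines isometries $\cD_\cC\rightarrow H$, which are compatible with refinement. By Lemma \ref{lem:dense} they extend to an isometry $J\colon\cM\otimes V_X\rightarrow H$, which intertwines $E\otimes1$ and $E$. For $T\in\cM^Y$ and $v\in V_Y$ we have $J(T\otimes v)=Tv$, and hence
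\[J(\tau(g)T\otimes\rho_\lambda(g)v)=\pi(g)Tv .\]
So $J$ is $G$-equivariant.

\paragraph{Step 4:} \emph{$\tau$ is reduced.}
Let $T\in\cM$ be fixed by $G_Y$. Choose $v\neq0$ in $V_X$ with $P_\cC v=v$ for some partition $\cC$ of $Y$. This is possible since $P_\cC\rightarrow1$ on $V_X$. Then $J(T\otimes v)$ lies in $P_\cC H\subseteq E_YH$. As $J$ is isometric and commutes with $E$, we get $T\in E_Y\cM$.
\end{proof}

\subsection*{Morphisms and uniqueness}
\addcontentsline{toc}{subsection}{Morphisms and uniqueness}

\begin{prop}\label{prop:hom}
Let $\tau,\tau'$ be reduced local representations on $\cM,\cM'$, and let $S\colon\tau\otimes\rho_\lambda\rightarrow\tau'\otimes\rho_\kappa$ be an intertwiner. If $\kappa\neq\lambda$, then $S=0$. If $\kappa=\lambda$, then $S=S_0\otimes1$ for an intertwiner $S_0\colon\tau\rightarrow\tau'$ which commutes with $E$.
\end{prop}

\begin{proof}
Passing to the adjoint if necessary, we may assume $|\lambda|\geq|\kappa|$. By Proposition \ref{prop:E} and Lemma \ref{lem:product}, $S$ commutes with $E\otimes1$. So it restricts to a $G_Y$-equivariant map
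\[E_Y\cM\otimes V^\lambda_Y\rightarrow E_Y\cM'\otimes V^\kappa_X ,\]
and $G_Y$ acts only on the second factors. By \ref{Neretin} and Lemma \ref{lem:tensor}(a), this map vanishes if $\kappa\neq\lambda$. In that case $S=0$ by Lemma \ref{lem:dense}.

If $\kappa=\lambda$, the map is the tensor product of an operator $S_Y$ with the inclusion. The $S_Y$ satisfy the hypotheses of \ref{glue} and extend to an operator $S_0$ commuting with $E$. Lemma \ref{lem:dense} gives $S=S_0\otimes1$, and equivariance of $S$ implies that of $S_0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take a maximal family of mutually orthogonal non-zero subrepresentations of the form $\tau\otimes\rho_\lambda$, with $\tau$ local and reduced. By Propositions \ref{prop:degree} and \ref{prop:split}, its sum is all of $\pi$. Countable direct sums of reduced local representations are reduced and local, so we can collect the terms with the same $\lambda$. Propositions \ref{prop:A} and \ref{prop:hom} give the remaining assertions.
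\end{proof}

\begin{cor}
The irreducible representations of $[R]$ are the $\tau\otimes\rho_\lambda$, where $\tau$ is induced by an irreducible reduced normal representation of $\Conf(R)$. Every representation of $[R]$ is contained in one which is induced by a normal representation of $\Conf(R)$.
\end{cor}

\begin{proof}
The first claim follows from the description of the intertwiners. For the second, embed $\tau\otimes\rho_\lambda$ in $\tau\otimes L^2(X^m)$. The latter is local for the spectral measure of the configuration $\omega\cup\{x_1,\ldots,x_m\}$.
\end{proof}

\section{Property (T) for full groups}\label{sect:T}

A Polish group has \emph{property (T)} if there are a compact subset $Q$ and $\kappa>0$ such that
\[\sup_{g\in Q}\|\pi(g)\xi-\xi\|\geq\kappa\|\xi\|\]
for all vectors in all representations without non-zero invariant vectors. In an arbitrary representation, the distance from $\xi$ to the invariant vectors is then at most $\kappa^{-1}$ times this supremum.

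\begin{setup}\label{setup:T}
The relation $R$ has \emph{property (T)} \cite{Zim81} if the following holds. Whenever a representation of $R$ has sections $\xi_n$ with $\|\xi_n(x)\|=1$ almost everywhere and $\|\tau(g)\xi_n-\xi_n\|\rightarrow0$ for all $g\in G$, it has a non-zero invariant section. We use three known facts.
\begin{itemize}
\item Property (T) passes to $R|Y$ whenever $\mu(Y)>0$ \cite{AD05}.
\item An ergodic relation with property (T) is strongly ergodic \cite{Pic07}.
\item If $R$ is strongly ergodic, there are a finite set $F\subseteq G$ and $\kappa>0$ with $\sum_{g\in F}\|gf-f\|^2\geq\kappa\|f\|^2$ for all $f\in L^2_0(X)$ \cite[Theorem A]{HMV19}.
\end{itemize}
\end{setup}

\begin{defn}\label{defn:rigid}
Let $X^{[2]}=\{(x,y)\in X^2\mid x\neq y\}$, with the diagonal action of $G$. The relation $R$ is \emph{pair-rigid} if there is no net of probability measures $\beta_i$ on $X^{[2]}$ such that
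\begin{enumerate}[(a)]
\item both marginals of $\beta_i$ are absolutely continuous with respect to $\mu$ and converge to $\mu$ in norm,
\item $\|g_*\beta_i-\beta_i\|\rightarrow0$ for every $g\in G$,
\item $\beta_i(B\times(X\setminus B))\rightarrow0$ for every $B\subseteq X$.
\end{enumerate}
\end{defn}

\begin{setup}\label{setup:Koopman}
Let $\beta$ be a probability measure on $X^{[2]}$ with absolutely continuous marginals. Let $\tilde\beta$ be a convex combination, with positive weights, of the translates of $\beta$ under the group $\Lambda$ from the proof of Proposition \ref{prop:A}. Then $\tilde\beta$ is quasi-invariant under $G$. The Koopman representation $\tau$ on $L^2(X^{[2]},\tilde\beta)$ is local, and the unit vector $\xi_\beta=(d\beta/d\tilde\beta)^{1/2}$ satisfies $\|\tau(g)\xi_\beta-\xi_\beta\|^2\leq\|g_*\beta-\beta\|$.
\end{setup}

We begin with the easier half of Theorem C.

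\begin{prop}\label{prop:necessary}
If $G$ has property (T), then $R$ has property (T) and is pair-rigid.
\end{prop}

\begin{proof}
Sections $\xi_n$ as in \ref{setup:T} satisfy $\|\tau(g)\xi_n-\tau(h)\xi_n\|^2\leq4d(g,h)$ by \eqref{eq:equi}. So they are asymptotically invariant uniformly on compact sets, and a non-zero invariant section exists.

Suppose that $(\beta_i)$ is a net as in Definition \ref{defn:rigid}. By \eqref{eq:equi} and (a), we have $\|\tau(g)\xi_{\beta_i}-\tau(h)\xi_{\beta_i}\|^2\leq8d(g,h)+o(1)$, uniformly in $g$ and $h$. Hence these vectors are also asymptotically invariant uniformly on compact sets. Property (T) provides nearby invariant unit vectors. These define $G$-invariant probability measures $\beta_i'$ on $X^{[2]}$ with absolutely continuous marginals and $\|\beta_i'-\beta_i\|\rightarrow0$.

Take a refining sequence of partitions into $2^n$ cells of equal measure which separates the points of a conull set. By \ref{conv}(i), all products of two different cells of the $n$th partition have the same $\beta_i'$-measure. Their total mass tends to $1$ as $n\rightarrow\infty$. Hence $\beta_i'(B\times(X\setminus B))=1/4$ for a cell $B$ of the first partition, which contradicts (c).
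\end{proof}

\subsection*{Almost invariant configurations}
\addcontentsline{toc}{subsection}{Almost invariant configurations}

From here until the proof of Theorem C is complete, we assume that $R$ has property (T) and is pair-rigid.

\begin{lem}\label{lem:gap}
\begin{enumerate}[(a)]
\item There are $\kappa>0$ and a finite set $F\subseteq G$ of fixed point free involutions such that $\sum_{\sigma\in F}\frac12(1-\sigma)\geq\kappa$ on $L^2_0(X)$.
\item There are $\kappa'>0$ and a finite set $F'\subseteq G$ such that $\max_{g\in F'}\|\tau(g)\xi-\xi\|\geq\kappa'\|\xi\|$ for every $L^2$-section $\xi$ of every representation of $R$ without non-zero invariant sections.
\item If $\mu(Y)>0$, then $R|Y$, with the normalised measure, has property (T) and is pair-rigid.
\end{enumerate}
\end{lem}

\begin{proof}
(a) As $G$ is simple, it is generated by the fixed point free involutions. So the finite set in \ref{setup:T} may be taken to consist of such elements, at the cost of a smaller constant.

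(b) Otherwise there is a net of such representations with asymptotically invariant unit vectors $\xi_i$. The functions $x\mapsto\|\xi_i(x)\|$ are asymptotically invariant too, so they converge to $1$ in $L^2(X)$ by (a). We may therefore replace $\xi_i$ by a section of constant norm $1$. By \eqref{eq:equi} and separability of $G$, we can extract an asymptotically invariant sequence. The direct sum of the corresponding representations contradicts property (T) of $R$.

(c) Only pair-rigidity needs proof. Suppose that $(\beta_i)$ is a net as in Definition \ref{defn:rigid} for $R|Y$. Choose a partition $\{X_j\}$ of $X$ and $\theta_j\in G$ with $\theta_j^{-1}X_j\subseteq Y$, and put
\[\beta_i'=\mu(Y)\sum_j(\theta_{j*}\beta_i)|_{X_j\times X_j}.\]
The total mass of $\beta'_i$ tends to $1$, and conditions (a) and (c) of the definition hold. Let $g\in G$ and $B=X_j\cap g^{-1}X_l$. On $\theta_j^{-1}B$, the map $\theta_l^{-1}g\theta_j$ agrees with an element of $G_Y$. Hence $\|g_*(\beta_i'|_{B\times B})-\beta_i'|_{gB\times gB}\|\rightarrow0$. Summing over $j,l$ and using condition (c) gives $\|g_*\beta_i'-\beta_i'\|\rightarrow0$. After normalisation, this contradicts pair-rigidity of $R$.
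\end{proof}

Below, $\lim_i$ denotes the limit along a fixed ultrafilter on an index set. The next lemma extends pair-rigidity to configurations of unbounded size.

\begin{lem}\label{lem:isolate}
Let $\nu_i$ be normal probability measures on $\Omega$. Assume that $\lim_i\|g_*\nu_i-\nu_i\|=0$ for all $g\in G$, and that $\lim_i\nu_i(\Omega_B)\rightarrow1$ as $\mu(B)\rightarrow0$. Then for every $\varepsilon>0$ there is a partition $\cC$ of $X$ with
\[\lim_i\nu_i\{\omega\mid\text{some cell of $\cC$ contains at least two points of }\omega\}\leq\varepsilon .\]
\end{lem}

\begin{proof}
Suppose that this fails for some $\varepsilon$. Apply Lemma \ref{lem:occupy} to the limiting law of the set of cells met by $\omega$. It yields a number $K$, independent of $\cC$, such that $\omega$ meets more than $K$ cells with limiting probability at most $\varepsilon/2$.

Let $\beta_i$ be the integral over $\{|\omega|\geq2\}$, with respect to $\nu_i$, of the uniform distribution on the ordered pairs of distinct points of $\omega$. These measures on $X^{[2]}$ have mass at most $1$, have absolutely continuous marginals and are asymptotically invariant. Put $\Delta_\cC=\bigcup_{C\in\cC}C\times C$. Suppose that $\omega$ meets at most $K$ cells and meets one of them twice. Then a random pair from $\omega$ lies in $\Delta_\cC$ with probability at least $(K+1)^{-2}$. This is clear if $|\omega|\leq K+1$, and otherwise follows by averaging over the subsets of $\omega$ with $K+1$ points. Consequently
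\[a:=\inf_\cC\,\lim_i\beta_i(\Delta_\cC)\geq\frac{\varepsilon}{2(K+1)^2}>0 .\]

Let $\delta>0$ and finitely many subsets of $X$ be given. Choose $\cC$ such that these sets are unions of cells and $\lim_i\beta_i(\Delta_\cC)\leq a+\delta$. For $g\in G$, the same bound holds for $g\Delta_\cC=\Delta_{g\cC}$. On the other hand, $\Delta_\cC\cap\Delta_{g\cC}=\Delta_{\cC\vee g\cC}$ has limiting measure at least $a$. Hence
\[\lim_i\big\|g_*(\beta_i|_{\Delta_\cC})-\beta_i|_{\Delta_\cC}\big\|\leq2\delta .\]
From the normalised restrictions we can thus select a net which satisfies (b) and (c) of Definition \ref{defn:rigid}. The square roots of its marginal densities are asymptotically invariant, so they converge to $1$ by Lemma \ref{lem:gap}(a). Condition (a) therefore holds as well, contradicting pair-rigidity.
\end{proof}

We now apply the classification. Given representations $(\pi_i,H_i)$, the abstract group $G$ acts on the Hilbert space ultraproduct of the $H_i$. The projections $P_B$ act on it coordinatewise.

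\begin{prop}\label{prop:ultra}
Assume that no $\pi_i$ has a non-zero invariant vector. If $\zeta$ is a $G$-invariant vector in the ultraproduct, then $P_D\zeta=0$ for every $D$ of positive measure.
\end{prop}

\begin{proof}
We reduce to an equicontinuous vector and then treat the two factors of Theorem B in turn.

\paragraph{Step 1:} \emph{We may assume that $P_B\zeta\rightarrow\zeta$ as $\mu(B)\rightarrow0$.}
By invariance and \ref{conv}(i), $\|P_B\zeta\|^2=h(\mu(B))$ for a non-increasing function $h$ on $(0,1]$. For $B\subseteq B'$ we have $\|P_B\zeta-P_{B'}\zeta\|^2=h(\mu(B))-h(\mu(B'))$. Comparing two small sets with their union shows that $P_B\zeta$ converges to a vector $\zeta'$ as $\mu(B)\rightarrow0^+$. This vector is invariant, and $P_B\zeta'=P_B\zeta$ whenever $\mu(B)>0$. We replace $\zeta$ by $\zeta'$ and show that it vanishes. Assume instead that $\zeta$ is represented by unit vectors $\zeta_i$.

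By Theorem B we can write
\[H_i\subseteq\bigoplus_{m\geq0}\cN_{i,m}\otimes L^2_0(X)^{\otimes m}\subseteq\bigoplus_{m\geq0}\cN_{i,m}\otimes L^2(X)^{\otimes m},\]
where the $\cN_{i,m}$ carry reduced local representations and $\cN_{i,0}\subseteq H_i$.

\paragraph{Step 2:} \emph{The configuration associated to an involution.}
Let $\sigma\in G$ be a fixed point free involution, $A$ a fundamental domain for it and $p\colon X\rightarrow A$ the quotient map. Splitting functions into their $\sigma$-even and $\sigma$-odd parts identifies $L^2(X)$ with $L^2(A\times\{+,-\})$. So $\cN_{i,m}\otimes L^2(X)^{\otimes m}$ carries a joint spectral measure for $\omega\in\Omega$ and $(a_1,s_1),\ldots,(a_m,s_m)\in A\times\{+,-\}$. The vector $\zeta_i$ turns $m$, $\omega$ and the $(a_j,s_j)$ into random variables, whose law we denote by $\Prob_i$. For fixed $m$, this law is absolutely continuous with respect to a product measure whose last $m$ factors are non-atomic. Hence the $a_j$ are almost surely distinct and lie outside $p(\omega)$. Put
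\[\omega^-=\{a_j\mid s_j=-\},\qquad\omega'=p(\omega)\cup\omega^- .\]

The group $[R|A]$ embeds in $G$ by $g\mapsto g\sigma g\sigma$. The spectral measure of $\omega'$ is normal and is semi-linear for this action, so the laws of $\omega'$ are asymptotically $[R|A]$-invariant. Let $B\subseteq A$. By Lemmas \ref{lem:product} and \ref{lem:tensor}(b), a vector fixed by $G_{B\cup\sigma B}$ is supported on the event $\omega'\cap B=\emptyset$. Therefore
\[\lim_i\Prob_i(\omega'\cap B\neq\emptyset)\leq\|\zeta-P_{B\cup\sigma B}\zeta\|^2 ,\]
which tends to $0$ with $\mu(B)$. By Lemma \ref{lem:gap}(c), we may apply Lemma \ref{lem:isolate} to $R|A$. For every $\varepsilon>0$ we obtain a partition $\cC$ of $A$ with
\begin{equation}\label{eq:isolated}
\lim_i\Prob_i\big(|\omega'\cap C|\geq2\text{ for some }C\in\cC\big)\leq\varepsilon .
\end{equation}

\paragraph{Step 3:} \emph{The summands with $m\geq1$ do not contribute.}
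For $C\in\cC$, let $\sigma_C$ agree with $\sigma$ on $C\cup\sigma C$ and with the identity elsewhere. Consider the event that $\omega'\cap C$ is a single point and that this point belongs to $\omega^-$. On this event, $\omega$ avoids $C\cup\sigma C$ and exactly one $(a_j,s_j)$ lies in $C\times\{-\}$. So $\sigma_C$ acts as $-1$ on the corresponding spectral subspace. Since $\sigma_C$ fixes $\zeta$, the event has limiting probability $0$. Together with \eqref{eq:isolated}, where $\varepsilon$ is arbitrary, this gives $\lim_i\Prob_i(\omega^-\neq\emptyset)=0$.

This holds for every $\sigma$, and we now write $\omega^-_\sigma$ to indicate the dependence. On the $m$th summand, $|\omega^-_\sigma|$ is the operator $\sum_{j=1}^m\frac12(1-\sigma^{(j)})$, where $\sigma^{(j)}$ acts on the $j$th copy of $L^2(X)$. Lemma \ref{lem:gap}(a) gives $\sum_{\sigma\in F}|\omega^-_\sigma|\geq\kappa m$ on $\cN_{i,m}\otimes L^2_0(X)^{\otimes m}$. As $|\omega^-_\sigma|\leq m$, we conclude that
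\[\kappa\Prob_i(m\geq1)\leq\sum_{\sigma\in F}\Prob_i(\omega^-_\sigma\neq\emptyset).\]
The right hand side has limit $0$. We may thus assume that $\zeta_i\in\cN_{i,0}$.

\paragraph{Step 4:} \emph{The local summand does not contribute.}
Take $\sigma$ and $\cC$ as in \eqref{eq:isolated} with $\varepsilon=1/2$, and let $C$ be a cell of the partition $\cC\cup\sigma\cC$ of $X$. The subspace $E\{|\omega\cap C|=1\}\cN_{i,0}$ is $G_C$-invariant. With the spectral measure of $\omega\cap C$, it is a local representation of $[R|C]$ which lives on singletons. By Proposition \ref{prop:A} and Example \ref{ex:one}, it is the space of sections of a representation of $R|C$. It has no non-zero invariant vector, because $\cN_{i,0}$ is reduced. Lemma \ref{lem:gap}(b), applied to $R|C$, yields $\lim_i\Prob_i(|\omega\cap C|=1)=0$.

The map $p$ is injective on each such $C$, so \eqref{eq:isolated} now implies $\lim_i\Prob_i(\omega=\emptyset)\geq1/2$. But by locality, $E\{\emptyset\}\cN_{i,0}$ consists of invariant vectors of $\pi_i$ and is therefore zero. This is a contradiction.
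\end{proof}

\begin{cor}\label{cor:window}
Let $D\subseteq C\subseteq X$ have positive measure. There is a finitely supported probability measure $w$ on $G_C$ such that $\|\pi(w)\eta\|\leq\frac12\|\eta\|$ for every representation $\pi$ of $G_C$ and every vector $\eta$ with $P_D\eta=\eta$ and $P_C\eta=0$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:gap}(c) we may assume $C=X$. Let $\cK$ be the pointwise closure of the set of functions $g\mapsto\langle\pi(g)\eta,\eta\rangle$, where $\eta$ is a unit vector as in the statement. If $\cK$ is empty there is nothing to prove. It is compact, and taking direct sums shows that it is convex. The function
\[\Phi(w,\varphi)=\sum_{g,h}w(g)w(h)\varphi(h^{-1}g)\]
is convex in $w$, and affine and continuous in $\varphi\in\cK$. By the minimax theorem \cite{Fan53}, $\inf_w\max_\varphi\Phi=\max_\varphi\inf_w\Phi$. It suffices to show that the right hand side vanishes.

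Every $\varphi\in\cK$ is the matrix coefficient of a vector $\eta=(\eta_i)$ in an ultraproduct, where the $\eta_i$ are as in the statement. Passing to cyclic subrepresentations, we may assume that the $\pi_i$ have no non-zero invariant vectors. Let $\zeta$ be the projection of $\eta$ onto the $G$-invariant vectors of the ultraproduct. It is the element of least norm in the closed convex hull of $G\eta$. Hence, by Proposition \ref{prop:ultra},
\[\inf_w\Phi(w,\varphi)=\|\zeta\|^2=\langle\zeta,\eta\rangle=\langle P_D\zeta,\eta\rangle=0 .\qedhere\]
\end{proof}

\subsection*{Construction of a Kazhdan set}
\addcontentsline{toc}{subsection}{Construction of a Kazhdan set}

Corollary \ref{cor:window} only controls vectors fixed by a prescribed subgroup $G_D$. To reach all vectors, we apply it on a sequence of smaller and smaller sets at the same time.

\begin{lem}\label{lem:three}
If $A=C\cup A'$ and $\mu(C\cap A')\geq\mu(A\setminus C)$, then $G_A=G_CG_{A'}G_C$.
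\end{lem}

\begin{proof}
Put $Z=A\setminus C$ and let $g\in G_A$. By \ref{conv}(i), some $c\in G_C$ maps $gZ\cap C$ into $C\cap A'$. Then $Z$ and $cgZ$ both lie in $A'$, so there is $a\in G_{A'}$ with $acg=\id$ on $Z$. This means $acg\in G_C$.
\end{proof}

\begin{proof}[Proof of Theorem C]
In view of Proposition \ref{prop:necessary}, it remains to construct a compact Kazhdan set.

\paragraph{Step 1:} \emph{The compact set.}
Choose $X=A_0\supseteq A_1\supseteq\cdots$ with $\mu(A_k)=2^{-k}$, and put $A_k=X$ for $k<0$. Let $L=65$. For $k\geq1-L$ define
\[C_k=A_k\setminus A_{k+L},\qquad D_k=A_{k+L-1}\setminus A_{k+L},\]
and let $w_k$ be the measure given by Corollary \ref{cor:window} for $D_k\subseteq C_k$. The sets $C_k$ with $k$ in a fixed residue class $r$ modulo $L$ are disjoint. Let $Q_r$ be the set of infinite products $\prod_{k\equiv r}g_k$ with $g_k\in\operatorname{supp}w_k\cup\{1\}$. Since $\mu(A_k)\rightarrow0$, it is a continuous image of a product of finite sets. Hence $Q=\bigcup_rQ_r$ is compact.

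Let $\pi$ have no non-zero invariant vectors, let $\xi$ be a unit vector and put $\delta=\sup_{g\in Q}\|\pi(g)\xi-\xi\|$. The projections $P_{A_k}$ increase from $0$ to $1$. So $\xi$ is the orthogonal sum of the vectors $\xi_k=(P_{A_{k+1}}-P_{A_k})\xi$, which vanish for $k<0$. We write
\[T_k=\pi(w_k),\qquad\Pi_k=P_{A_{k+L}}-P_{A_k},\qquad q_k(v)=\big(\|v\|^2-\|T_kv\|^2\big)^{1/2}.\]
As $T_k$ is a contraction, $q_k$ is a seminorm with $q_k(v)\leq\|v\|$.

\paragraph{Step 2:} \emph{An upper bound.}
Fix a residue class. For $j$ and $k$ in this class, $C_j$ is either contained in $A_k$ or disjoint from it. So the $T_j$ commute with each other and with the $\Pi_k$, and the $\Pi_k$ are mutually orthogonal with sum $1$. Let $J$ be a finite subset of the class and $T=\prod_{j\in J}T_j$. Then $\|T\xi-\xi\|\leq\delta$, while $\|T\Pi_k\xi\|\leq\|T_k\Pi_k\xi\|$ for $k\in J$. It follows that $\sum_{k\in J}q_k(\Pi_k\xi)^2\leq1-\|T\xi\|^2\leq2\delta$. Summing over the classes, we get
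\begin{equation}\label{eq:upper}
\sum_{k\geq1-L}q_k(\Pi_k\xi)^2\leq2L\delta .
\end{equation}

\paragraph{Step 3:} \emph{A lower bound.}
Write $\Pi_k\xi=\eta_k+\xi_{k+L-1}$, where $\eta_k=\xi_k+\cdots+\xi_{k+L-2}$. The vector $\eta_k$ is fixed by $G_{A_{k+L-1}}$ and satisfies $P_{A_k}\eta_k=0$. Put $\eta_k'=(1-P_{C_k})\eta_k$. Elements of $G_{C_k}$ move $\eta_k$ by at most $2\|\eta_k'\|$. By Lemma \ref{lem:three} with $A'=A_{k+L-1}$, elements of $G_{A_k}$ move it by at most $4\|\eta_k'\|$. Since $0$ lies in the closed convex hull of $\pi(G_{A_k})\eta_k$, we obtain $\|\eta_k\|\leq4\|\eta_k'\|$.

The vector $\eta_k'$ is fixed by $G_{D_k}$, so Corollary \ref{cor:window} applies to it. Hence
\[\tfrac3{64}\|\eta_k\|^2\leq\tfrac34\|\eta_k'\|^2\leq q_k(\eta'_k)^2=q_k(\eta_k)^2\leq2q_k(\Pi_k\xi)^2+2\|\xi_{k+L-1}\|^2 .\]
Each $\xi_j$ with $j\geq0$ occurs in exactly $L-1=64$ of the $\eta_k$. Summing over $k$ and using \eqref{eq:upper} gives $3\leq4L\delta+2$. Thus $\delta\geq1/260$.
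\end{proof}

\subsection*{Comparison with the von Neumann algebra}
\addcontentsline{toc}{subsection}{Comparison with the von Neumann algebra}

We use property (T) of Connes and Jones \cite{CJ85} in the equivalent form of \cite[Section 4]{Pop06}. Let $M$ be a $\mathrm{II}_1$ factor. A net of unit vectors $\xi_i$ in $M$-bimodules is \emph{almost tracial} if the states $x\mapsto\langle x\xi_i,\xi_i\rangle$ and $x\mapsto\langle\xi_ix,\xi_i\rangle$ converge to the trace in norm. It is \emph{almost central} if $\|x\xi_i-\xi_ix\|\rightarrow0$ for all $x\in M$. For an almost tracial net, Kaplansky's density theorem shows that it suffices to check this on a self-adjoint generating set. The factor has \emph{property (T)} if, for every almost tracial and almost central net, the distance from $\xi_i$ to the central vectors tends to $0$.

\begin{proof}[Proof of Theorem D]
The factor $M=L(R)$ is generated by the canonical unitaries $u_g$, $g\in G$, and $\|u_g-u_h\|_2^2=2d(g,h)$. Every bimodule therefore carries the representation $\pi(g)\xi=u_g\xi u_g^*$ of $G$, whose invariant vectors are the central ones. An almost tracial net satisfies $\|\pi(g)\xi_i-\pi(h)\xi_i\|^2\leq8d(g,h)+o(1)$, uniformly in $g$ and $h$. If the net is also almost central, it is thus asymptotically invariant uniformly on compact sets. So property (T) of $G$ implies that of $M$.

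Now let $R$ come from a free action of $\Gamma$, and let $M=L^\infty(X)\rtimes\Gamma$ have property (T). We verify the conditions of Theorem C by a standard construction (cf.\ \cite{Ioa10}). Let $(\tau,\cK)$ be a representation of $\Gamma$, together with two commuting, normal and $\Gamma$-covariant representations $a\mapsto a^{(1)}$ and $a\mapsto a^{(2)}$ of $L^\infty(X)$ on $\cK$. Then $\cK\otimes\ell^2(\Gamma)$ is an $M$-bimodule with
\[au_s(\xi\otimes\delta_t)=a^{(1)}\tau(s)\xi\otimes\delta_{st},\qquad(\xi\otimes\delta_t)au_s=(a\circ t^{-1})^{(2)}\xi\otimes\delta_{ts}.\]
If $\sum_t\eta_t\otimes\delta_t$ is central, then $\eta_e$ is $\Gamma$-invariant and $a^{(1)}\eta_e=a^{(2)}\eta_e$ for all $a$.

First let $\cK$ be the space of sections of a representation of $R$, with $a^{(1)}=a^{(2)}=a$. For sections $\xi_n$ as in \ref{setup:T}, the vectors $\xi_n\otimes\delta_e$ are almost tracial and almost central. A nearby central vector yields a non-zero invariant section. So $R$ has property (T).

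Next let $(\beta_i)$ be a net as in Definition \ref{defn:rigid}. Take $\cK_i=L^2(X^{[2]},\tilde\beta_i)$ from \ref{setup:Koopman}, with $L^\infty(X)$ acting through the two coordinates. The vectors $\xi_{\beta_i}\otimes\delta_e$ are almost tracial by (a), and almost central by (b) and (c). Since $X^{[2]}$ omits the diagonal, every central vector has $\eta_e=0$ and is orthogonal to $\xi_{\beta_i}\otimes\delta_e$. This contradiction shows that $R$ is pair-rigid.
\end{proof}

\begin{ex}
Let $\Gamma=\SL_3(\Z)$. The orbit relations of all its free ergodic probability measure preserving actions have property (T).
\begin{enumerate}[(a)]
\item For the standard action on $\T^3$, $L(R)$ is the group factor of the Kazhdan group $\Z^3\rtimes\SL_3(\Z)$. It has property (T) by \cite{CJ85}, so $[R]$ is a Kazhdan group.
\item For the Bernoulli action on $\T^\Gamma$, let $\theta_t$ rotate every coordinate by the angle $t\neq0$, and let $\beta_t$ be the law of $(x,\theta_tx)$. These measures are $\Gamma$-invariant and satisfy (a) and (c) of Definition \ref{defn:rigid} as $t\rightarrow0$. Since elements of $[R]$ act piecewise by elements of $\Gamma$, condition (b) follows. Hence $[R]$ is not a Kazhdan group.
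\end{enumerate}
\end{ex}

\begin{rem}
The Kazhdan set constructed above is compact, and we do not know whether a finite one exists. We also do not know whether the converse in Theorem D holds for relations which do not come from a free action.
\end{rem}

\appendix
\section{Spectral measures on the space of configurations}\label{app}

This appendix contains the two facts on random sets used in the main text. Both rest on testing against a random union of cells (cf.\ \cite{Tsi04}).

\begin{lem}\label{lem:occupy}
Let $\varepsilon,\delta\in(0,1)$, and choose $K$ with $(1-\varepsilon\delta)^K\leq1/2$. Let $S$ be a random subset of a partition $\cC$ of $X$. Assume that $\Prob(S\cap\mathcal A\neq\emptyset)\leq\varepsilon$ for every family $\mathcal A\subseteq\cC$ of total measure at most $\delta$. Then $\Prob(|S|>K)\leq4\varepsilon$.
\end{lem}

\begin{proof}
Choose $\mathcal A$ independently of $S$, by including each cell independently with probability $\varepsilon\delta$. By Markov's inequality, its total measure exceeds $\delta$ with probability at most $\varepsilon$. Hence
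\[\tfrac12\Prob(|S|>K)\leq\mathbb E\big[1-(1-\varepsilon\delta)^{|S|}\big]=\Prob(S\cap\mathcal A\neq\emptyset)\leq2\varepsilon .\qedhere\]
\end{proof}

\begin{lem}\label{lem:spectral}
Let $(E_Y)_{Y\subseteq X}$ be projections with $E_{Y\cup Y'}=E_YE_{Y'}$, such that $E_Y=1$ for null sets and $E_Y\rightarrow1$ strongly as $\mu(Y)\rightarrow0$. Then there is a unique spectral measure $E$ on $\Omega$ with $E(\Omega_Y)=E_Y$ for all $Y$.
\end{lem}

\begin{proof}
Identify the Borel space $X$ with the Cantor set, and let $\cC_n$ be the partition into cylinders of length $n$. To $S\subseteq\cC_n$ assign the projection $\prod_{C\in S}(1-E_C)\prod_{C\notin S}E_C$. This defines spectral measures on the finite sets $2^{\cC_n}$. They are compatible with the maps which send a family of cells to the family of their parents. The projective limit is the space of closed subsets of $X$. On it we obtain a spectral measure $E$ with $E\{\omega\mid\omega\cap Y=\emptyset\}=E_Y$ for all clopen $Y$.

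Let $\xi$ be a unit vector and $\varepsilon\in(0,1)$. Choose $\delta$ with $\|\xi-E_Y\xi\|^2\leq\varepsilon$ for $\mu(Y)\leq\delta$. By Lemma \ref{lem:occupy}, the measure $\langle E(\cdot)\xi,\xi\rangle$ gives mass at most $4\varepsilon$ to the sets which meet more than $K$ cells of $\cC_n$. Here $K$ does not depend on $n$. Letting $n\rightarrow\infty$ and then $\varepsilon\rightarrow0$ shows that $E$ is concentrated on $\Omega$.

If $Y_n$ increases or decreases to $Y$, then $E_{Y_n}\rightarrow E_Y$ strongly by the hypotheses. Moreover, $\Omega_{Y_n}$ converges monotonically to $\Omega_Y$; in the decreasing case this uses that configurations are finite. By the monotone class theorem, $E(\Omega_Y)=E_Y$ for all Borel sets $Y$. Uniqueness holds because the sets $\Omega_Y$ are closed under finite intersections and generate the Borel structure.
\end{proof}

\end{document}
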